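# The hexagonal circle packing is strongly solid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove L. Fejes Tóth's conjecture that the hexagonal packing of equal discs in the Euclidean plane remains solid when one disc is removed. We round the edges of a Delaunay triangulation to lattice vectors and count the triangles that fail to close up. For a suitable counterexample, an equilibrium stress forces the average count to be at least three. An area estimate forces it to be less than three.

## 1. Introduction

A packing of discs is *solid* if no finite subfamily can be rearranged so as to form, together with the remaining discs, a packing not congruent to the original [7]. It is *strongly solid* if it remains solid after any one disc is removed. L. Fejes Tóth conjectured that the hexagonal packing is strongly solid [7, 8]. The conjecture is recorded as open in [4] and in [5, Conjecture 1].

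**Previous results.** The hexagonal packing itself is solid [7]. A. Bezdek [2] proved strong solidity for the incircles of the hyperbolic tilings $\{p,3\}$ with $p\ge8$. In Euclidean space, Bárány and Dolbilin [1] and Bezdek, Bezdek and Connelly [3] proved stability theorems, which concern rearrangements that move each disc only slightly. Heppes [9] studied the related question for the tiling by hexagons. Connelly and Dickinson [5] formulated a stronger conjecture about packings of tori, and verified it for certain jammed packings whose contact graphs consist of rhombi and triangles. To my knowledge, the case of arbitrary finite rearrangements has remained open.

**The result.** Identify the plane with $\mathbb C$, and put
$$\kappa=\pi/3,\qquad \omega=e^{i\kappa},\qquad \Lambda=\mathbb Z[\omega].$$
A *configuration* is a set $X\subset\mathbb C$ whose points have mutual distances at least $1$ and which differs from $\Lambda$ in finitely many points. Its *deficit* is
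$$\delta(X)=|\Lambda\setminus X|-|X\setminus\Lambda|.$$
Moving finitely many points does not change the deficit.

**Theorem.** *Every configuration with $\delta(X)\le1$ is contained in $\Lambda$. In particular, the hexagonal packing is strongly solid.*

**Corollary.** *Any $n\ge1$ non-overlapping discs of diameter $1$, none centred at a point of $\Lambda$, together overlap at least $n+2$ of the discs of diameter $1$ centred at $\Lambda$. This is sharp for every $n$.*

We do not treat the hyperbolic case $p=7$ or the torus conjecture of [5].

**Method and credit.** One step is related to DeBlois's centered dual decomposition [6]. A Delaunay cell that does not contain its circumcentre can have small area despite having a long side. It should therefore be accounted for together with its neighbour across that side. Once this is done, a small total area restricts the combinatorics of the tessellation. Section 5 contains a weighted Euclidean analogue of this idea: a triangle with a large angle passes part of its defect across its longest side. No theorem of [6] is needed.

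Section 2 is the classical area argument for Thue's theorem. Equilibrium stresses are a standard tool in the rigidity theory of packings [3, 5]. Assigning lattice vectors to Delaunay edges in order to locate dislocations is familiar in crystallography [10].

Throughout, a *unit* is a sixth root of unity. For $z\in\Lambda$, let $\|z\|$ be the least number of units with sum $z$. This satisfies the triangle inequality, and $\|z\|\ge\frac2{\sqrt3}|\operatorname{Im}z|$. A *counterexample* is a configuration $X\not\subset\Lambda$ with $\delta(X)\le1$.

## 2. The area budget

Call a configuration *saturated* if every point of the plane is at distance less than $1$ from it. For a saturated $X$, fix a Delaunay triangulation. We use three standard facts.

- Every triangle has circumradius less than $1$.
- The two angles opposite an edge have sum at most $\pi$.
- Two points of $X$ at distance less than $\sqrt2$ are joined by an edge, since their closed diametral disc contains no other point of $X$.

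By the last fact, the triangulation agrees with the lattice triangulation outside a bounded set.

Write the side lengths of a triangle $T$ as $\ell_1\ge\ell_2\ge\ell_3\ge1$, and the opposite angles as $\gamma\ge\alpha\ge\beta$. By the law of sines every angle exceeds $\pi/6$, so $\pi/3\le\gamma<2\pi/3$. Define the *excess*
$$c(T)=\frac{2}{\sqrt3}\operatorname{area}(T)-\frac12=\frac{\ell_2\ell_3\sin\gamma}{\sqrt3}-\frac12\ \ge\ \frac{\ell_2\ell_3-1}{2}.\tag{1}$$
It is nonnegative, and it vanishes only for the equilateral triangle of side $1$.

**Lemma 1.** *Every counterexample is saturated, has deficit $1$, and satisfies $\sum_Tc(T)=1$.*

*Proof.* A triangulated polygon with $i$ interior and $j$ boundary vertices has $2i+j-2$ triangles. Apply this to a large lattice hexagon. A saturated configuration $X'$ has $2\delta(X')$ fewer triangles there than $\Lambda$ has, with the same total area. Hence $\sum_Tc(T)=\delta(X')$. If $\delta(X')\le0$, all triangles are unit equilateral, so $X'=\Lambda$.

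Now extend a counterexample $X$ to a saturated configuration $X'$ by adding finitely many points. Since $X'\ne\Lambda$, we have $1\le\delta(X')\le\delta(X)\le1$. Thus $X'=X$. ∎

## 3. A counterexample with a stress

**Lemma 2.** *If a counterexample exists, then there is one, $X=B\sqcup C$ with $B$ finite, together with a number $d\in[1,1.1)$ and a nonempty finite set of "stressed" edges $xy$ with weights $\lambda_{xy}>0$, such that the following hold.*

1. *$C\subset\Lambda$, and $C$ is connected by edges of length $1$.*
2. *Each point of $B$ is at distance at least $d$ from every other point of $X$. Each stressed edge has length $d$ and has an endpoint in $B$.*
3. *For every $x\in B$ we have $\sum_y\lambda_{xy}(y-x)=0$.*
4. *For some stressed edge, $y-x$ is not a unit.*
5. *Any two endpoints $x,x'$ of stressed edges satisfy $(d-1)|x-x'|\le1/20$.*

*Proof.* We use Gordan's alternative in the following form. Take a finite family of pairs of points, each meeting $B$. Either some assignment of velocities to $B$, with $C$ fixed, strictly increases all their distances to first order, or there are nonnegative weights on the pairs, not all zero, satisfying property 3.

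Start with any counterexample $X$. Let $C$ be the infinite component of the unit-distance graph on $X\cap\Lambda$, and put $B=X\setminus C$. Apply the alternative to the pairs at distance $1$ that meet $B$.

*Case 1: the weights exist.* Take $d=1$ and call the pairs of positive weight stressed. Only property 4 needs proof. An extreme point $x$ of the convex hull of the stressed edges cannot satisfy the equation in property 3, so $x\in C$. Let $xy$ be stressed. If $y-x$ were a unit, then $y$ would also lie in $C$. This is impossible, because the pair meets $B$.

*Case 2: the velocities exist.* After a small motion, every point of $B$ is *loose*, meaning that it is at distance greater than $1$ from all other points. Call a lattice point *open* if it is not in $C$. The original $X$ had a point outside $\Lambda$. That point is at distance less than $1$ from all three vertices of a lattice triangle containing it, so those vertices are open.

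We use the following *loosening step*. Suppose a lattice triangle has two open vertices and a third vertex $x\in C$. The points at distance $1$ from $x$ are among its other four lattice neighbours, which lie in a closed half-plane with $x$ on its boundary. Moving $x$ slightly towards the midpoint of the two open vertices makes it loose. Transfer it from $C$ to $B$.

Choose an integer $R\ge100$ such that the hexagon $K$ with vertices $R\omega^j$ contains all open points. Apply the loosening step along chains of adjacent lattice triangles in $K$. We arrive at
$$C=\Lambda\setminus K,\qquad |B|=3R(R+1),$$
with every point of $B$ loose.

Every point at distance at least $1$ from this $C$ lies in $K$. By compactness, we can therefore reposition $B$ so as to maximise the least distance $d$ among pairs meeting $B$. Then $d>1$. By maximality, Gordan's alternative gives weights on the pairs at distance $d$ that meet $B$. Call the pairs of positive weight stressed.

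The new $X$ is still a counterexample, since $\Lambda$ minus one point has no loose point. At least $R(R+1)$ triangles have a vertex in $B$, and each of them has $\ell_2\ge d$. By (1) and Lemma 1,
$$d-1\le\frac{2}{R(R+1)}.$$
In particular $d<1.1$, so the stressed pairs are edges. Their endpoints are at mutual distance at most $2R+4$, which gives property 5. Property 4 holds because $d>1$. ∎

From now on, $X$ is as in Lemma 2.

## 4. A stress forces three defects on average

For $0<t<\kappa$, round a direction $\theta$ to the unit
$$\zeta_t(\theta)=\omega^{\lfloor(\theta+t)/\kappa\rfloor}.$$
Then $\zeta_t(\theta+\kappa)=\omega\zeta_t(\theta)$ and $\zeta_t(j\kappa)=\omega^j$. We identify an oriented edge $e$ with its vector and write $\theta_e$ for its direction.

A *labelling* assigns to each oriented edge a step function $t\mapsto Z_t(e)\in\Lambda$ on $(0,\kappa)$, subject to two conditions:

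- reversing an edge changes the sign of its label;
- $Z_t(e)=\zeta_t(\theta_e)$ if $e$ is stressed or has length $1$.

Orient all triangle boundaries anticlockwise, and put
$$b_t(T)=\sum_{e\in\partial T}Z_t(e),\qquad N(t)=\sum_T\|b_t(T)\|.$$
We call $b_t(T)$ the *defect* of $T$. Write $\langle F\rangle=\kappa^{-1}\int_0^\kappa F(t)\,dt$.

**Proposition 3.** *Every labelling satisfies $\langle N\rangle\ge3$.*

*Proof.* Unit lattice edges are labelled by their own vectors. Hence only finitely many defects are nonzero, and $\sum_Tb_t(T)=0$. It follows that a simple closed edge path $\Gamma$ satisfies
$$N(t)\ge2\Big\|\sum_{e\in\Gamma}Z_t(e)\Big\|,\tag{2}$$
because the defects inside $\Gamma$ and those outside it have opposite sums. Put $M(t)=\lfloor N(t)/2\rfloor$.

If $N\ge3$ everywhere, we are done. Otherwise consider any $t_0$ with $N(t_0)\le2$.

**Step 1: a monotone path.** At time $t_0$ either all defects vanish, or there are just two nonzero defects and they are opposite units. Rotate the configuration and the labels by a multiple of $\kappa$ so that all these defects are real. This does not change the function $N$.

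Now $\operatorname{Im}Z_{t_0}$ sums to zero around every triangle. So there is a function $h:X\to\mathbb R$ with $h(y)-h(x)=\operatorname{Im}Z_{t_0}(xy)$ on all edges. Since $C$ is connected, we may take $h(x)=\operatorname{Im}x$ on $C$.

Orient each stressed edge so that $\operatorname{Re}e\ge0$, and define the unit
$$z_e=|\operatorname{Re}\zeta_{t_0}(\theta_e)|+i\operatorname{Im}\zeta_{t_0}(\theta_e).$$
The quantity $\operatorname{Im}(e-z_e)$ is the increment along $e$ of the function $\operatorname{Im}x-h(x)$, which vanishes on $C$. Equilibrium at $B$ therefore gives $\sum_e\lambda_e\operatorname{Im}e\,\operatorname{Im}(e-z_e)=0$. Consequently
$$\sum_e\lambda_e\operatorname{Re}e\,\operatorname{Re}(e-z_e)=\sum_e\lambda_e\big(d^2-\operatorname{Re}(\bar e z_e)\big)>0.\tag{3}$$
The inequality is strict by property 4.

The numbers $\lambda_e\operatorname{Re}e$ form a nonnegative flow that is conserved at each point of $B$. Its support is acyclic, because the real part strictly increases along it. The flow is thus a positive combination of directed paths with both endpoints in $C$ and all other vertices in $B$. By (3), one of these paths $P$, say from $x_0$ to $x_1$, has $\operatorname{Re}\sum_P(e-z_e)>0$.

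This sum equals $x_1-x_0-\sum_Pz_e$, so it lies in $\Lambda$. Its imaginary part is zero, because $\operatorname{Im}x-h(x)$ vanishes at both ends. Hence
$$\sum_{e\in P}(e-z_e)\ \text{ is a positive integer.}\tag{4}$$

Close $P$ by a simple path of unit edges in $C$. Then (2) gives, for every $t$,
$$\|D(t)\|\le M(t),\qquad\text{where}\quad D(t)=\sum_{e\in P}\big(e-\zeta_t(\theta_e)\big).\tag{5}$$
By (4), $\operatorname{Re}D(t_0)\ge1$, so $N(t_0)=2$. Since $t_0$ was any time with $N(t_0)\le2$, we have shown that $N\ge2$ everywhere.

**Step 2: counting edges of the path.** All directions on $P$ lie in $(-\pi/2,\pi/2)$. For an edge with $0<|\theta_e|<\kappa$, let $\tau_e\in(0,\kappa)$ be congruent to $-\theta_e$ modulo $\kappa$. The function $\operatorname{Im}\zeta_t(\theta_e)$ has exactly one jump, of size $+\sqrt3/2$, at $t=\tau_e$. For every other edge of $P$ this function is constant.

Divide the edges with $0<|\theta_e|<\kappa$ into two classes.

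- An edge is *early* if $\tau_e\le t_0$. Put $\varepsilon_e=\tau_e$. Then $z_e\in\{1,\omega\}$ and $e/d=z_e\exp(-i\varepsilon_e)$.
- An edge is *late* if $\tau_e>t_0$. Put $\varepsilon_e=\kappa-\tau_e$. Then $z_e\in\{\omega^{-1},1\}$ and $e/d=z_e\exp(i\varepsilon_e)$.

We have $\operatorname{Im}D(t_0)=0$, and all the jumps have the same sign. So (5) implies
$$\begin{aligned}
\#\{e\text{ early}:\varepsilon_e>s\}&\le M(s)&&(0<s<t_0),\\
\#\{e\text{ late}:\varepsilon_e>s\}&\le M(\kappa-s)&&(0<s<\kappa-t_0).
\end{aligned}\tag{6}$$
Both counts vanish for larger $s$.

**Step 3: two integral inequalities.** Put
$$L_\pm(v)=\operatorname{Re}\big(v\exp(\pm i\pi/6)\big),\qquad g(s)=\max\{0,\sin(\pi/6-s)\}.$$
By (4) and property 5,
$$\sum_{e\in P}L_\pm(e/d-z_e)\ge\frac{\sqrt3}2-\frac1{20}.\tag{7}$$
The summands for $L_+$ are as follows, with $\varepsilon=\varepsilon_e$.

| Edge | $L_+(e/d-z_e)$ | Upper bound |
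|---|---|---|
| early, $z_e=\omega$ | $\sin\varepsilon$ | $\int_0^\varepsilon\cos s\,ds$ |
| early, $z_e=1$ | $\cos(\frac\pi6-\varepsilon)-\cos\frac\pi6$ | $\int_0^\varepsilon\cos s\,ds$ |
| late, $z_e=\omega^{-1}$ | $\cos(\frac\pi6-\varepsilon)-\cos\frac\pi6$ | $\int_0^\varepsilon g(s)\,ds$ |
| late, $z_e=1$ | $\cos(\frac\pi6+\varepsilon)-\cos\frac\pi6$ | $0$ |
| $\kappa\le\theta_e<\frac\pi2$ | $\cos(\theta_e+\frac\pi6)$ | $0$ |
| $-\frac\pi2<\theta_e\le-\kappa$ | $\cos(\theta_e+\frac\pi6)-\cos\frac\pi6$ | $0$ |
| $\theta_e=0$ | $0$ | $0$ |

Complex conjugation gives the table for $L_-$, with early and late exchanged. Combining these bounds with (6) and (7), we obtain
$$\int_0^{t_0}M(s)\cos s\,ds+\int_0^{\pi/6}M(\kappa-s)g(s)\,ds\ge\frac{\sqrt3}2-\frac1{20},\tag{8}$$
$$\int_0^{\kappa-t_0}M(\kappa-s)\cos s\,ds+\int_0^{\pi/6}M(s)g(s)\,ds\ge\frac{\sqrt3}2-\frac1{20}.\tag{9}$$
These inequalities no longer mention the path. They hold for every $t_0$ with $N(t_0)=2$.

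**Step 4: conclusion.** Let $t_-$ and $t_+$ be the infimum and supremum of those times. By continuity, (8) holds at $t_-$ and (9) holds at $t_+$. Put
$$a=t_-+(\kappa-t_+),\qquad m=\int_0^\kappa(M-1)\,dt,\qquad E=\int_0^\kappa(N-2)\,dt.$$

Add the two inequalities. The two cosine integrals involve values of $M$ on disjoint intervals, and so do the two $g$-integrals. Also $M\ge1$, $g\le\frac12$ and $\int_0^{\pi/6}g=1-\frac{\sqrt3}2$. Therefore
$$(a+m)+\Big(2-\sqrt3+\frac m2\Big)\ge\sqrt3-\frac1{10},$$
and so $a+\frac32m>1.36$.

Everywhere we have $N-2\ge2(M-1)\ge0$, so $E\ge2m$. Outside $[t_-,t_+]$ we have $N\ge3$, and hence $N-2\ge M$. This gives $E\ge a+m$. Thus
$$\tfrac54E\ge(a+m)+\tfrac14(2m)>1.36.$$
So $E>1.08>\kappa$, and $\langle N\rangle=2+E/\kappa>3$. ∎

## 5. A labelling controlled by area

We now construct a labelling with $\langle\|b_t(T)\|\rangle\le3c(T)$ for every triangle. Simply rounding all directions would not work. A triangle with sides close to $1,1,\sqrt3$ has almost no excess, but would have a nonzero defect for nearly all $t$. The labels below move this defect across the long side.

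### 5.1 Two functions of one variable

Put $f(\psi)=0$ for $\psi\le\kappa$, and
$$f(\psi)=\Big(\frac\psi\kappa-1\Big)-\Big(\sqrt3\sin\psi-\frac32\Big)\qquad(\kappa\le\psi\le2\kappa).$$
On $[\kappa,2\kappa]$ the function $f$ increases from $0$ to $1$, and $f(\psi)\le\psi/\kappa-1$. For $0\le q\le2$ define
$$W(q)=f\Big(\arccos\frac{1-q}2\Big),\qquad H(q)=\frac{\sqrt3}2\sqrt{3+4q}+\frac9\pi\arcsin\frac1{2\sqrt{1+q}}-3.$$

**Lemma 4.** *We have $W(q)\le0.34q$ on $[0,\frac43]$, $W(q)\le0.4q$ on $[0,\frac32]$, and $W(q)\le q/2$ on $[0,2]$. Moreover $W(0)=H(0)=0$, and $W<H$ on $(0,\frac43]$.*

*Proof.* With $\cos\psi=(1-q)/2$, we have
$$W'(q)=\frac{3/\pi-\sqrt3\cos\psi}{2\sin\psi}.$$
Its derivative with respect to $\psi$ is $(\sqrt3-\frac3\pi\cos\psi)/(2\sin^2\psi)>0$, so $W$ is convex. Direct evaluation gives $W(0)=H(0)=0$, $W(2)=1$, and
$$W(\tfrac12)=0.0816\ldots,\qquad W(\tfrac43)=0.4520\ldots,\qquad H(\tfrac43)=0.4553\ldots.$$
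In particular $W(\frac32)\le\frac34(0.453)+\frac14<0.6$. The three linear bounds follow by convexity.

Next,
$$H'(q)=\frac{\sqrt3-\dfrac9{2\pi(1+q)}}{\sqrt{3+4q}}.$$

On $[0,\frac12]$, use $1/(1+q)\le1-2q/3$. The numerator is at least $0.29+0.9q$, and the denominator is at most $1.74+1.2q$. Hence $H(q)\ge q/6$, whereas $W(q)\le0.164q$ by convexity.

On $[\frac12,\frac43]$, use $1/(1+q)\ge(3-q)/4$. The numerator is at most $0.66+0.36q$. The denominator is at least $1.8+0.78q$, by concavity. Hence $H'<0.41$, and
$$H(q)\ge0.455-0.41(\tfrac43-q)>0.453-0.44(\tfrac43-q)\ge W(q).$$
The last inequality holds at both endpoints, and so throughout by convexity. ∎

### 5.2 Estimates for one triangle

For a triangle $T$, with notation as in Section 2, put
$$q_i=\ell_i^2-1,\qquad Q=q_2+q_3,\qquad \Delta=(\alpha-\beta)/\kappa.$$

**Lemma 5.** *If $q_2>\frac43$, then $3c(T)>1$. If $q_2\le\frac43$, then*
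$$3c(T)\ge\tfrac34Q\qquad\text{and}\qquad3c(T)\ge\Delta+H(q_2)+\tfrac12q_3.$$

*Proof.* Compare $T$ with the isosceles triangle with sides $\ell_2,\ell_2,\ell_3$. Its base angle is $\gamma_0=\arccos\frac1{2r}$, where $r=\ell_2/\ell_3<2$. Since $\ell_1\ge\ell_2$, we have $\gamma\ge\gamma_0$.

Also $\beta>\pi/6$ and $\sin\alpha=r\sin\beta>r/2$. Convexity of $\arcsin$ gives $\arcsin\frac r2+\arcsin\frac1{2r}\ge\frac\pi3$. Hence
$$\pi-\gamma=\alpha+\beta>\frac\pi6+\arcsin\frac r2\ge\gamma_0.$$
So $\sin\gamma\ge\sin\gamma_0$, and
$$c(T)\ge I(q_2,q_3):=\frac{\sqrt{(1+q_3)(3+4q_2-q_3)}}{2\sqrt3}-\frac12.$$

For $0\le q_3\le q_2$ we have $\partial I/\partial q_3=\cot\beta_0/(2\sqrt3)\ge\frac16$, where $\beta_0\le\pi/3$ is the apex angle of the isosceles triangle. Thus
$$3c(T)\ge\frac{\sqrt3}2\sqrt{3+4q_2}-\frac32+\frac{q_3}2.\tag{10}$$
This exceeds $1$ when $q_2>\frac43$.

The function $I$ is concave, because the geometric mean of two positive affine functions is concave. It equals $Q/4$ at $(0,0)$, $(\frac43,0)$ and $(\frac43,\frac43)$. So $I\ge Q/4$ on the triangle with these vertices.

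Finally, the law of tangents gives $\tan\frac{\alpha-\beta}2=\frac{r-1}{r+1}\cot\frac\gamma2$. Therefore $\alpha-\beta$ is at most its value $3\gamma_0-\pi$ for the isosceles triangle, and
$$\Delta\le\frac32-\frac9\pi\arcsin\frac1{2\ell_2}.$$
Together with (10), this proves the last assertion. ∎

### 5.3 The labels

For an edge $e$ of length $\ell$, let $q(e)=\ell^2-1$, and let $\gamma(e)$ be the larger of the two angles opposite $e$. Define
$$w(e)=\begin{cases}0&\text{if $e$ is stressed},\\ f(\gamma(e))&\text{if $e$ is not stressed and }q(e)\le\frac43,\\ \max\{\frac12,f(\gamma(e))\}&\text{if }q(e)>\frac43.\end{cases}$$
Stressed edges have $q<\frac43$, so these cases are disjoint. Put
$$\varphi(e)=\kappa\Big(1-\frac{w(e)}2\Big),\qquad Z_t(e)=\zeta_t\big(\theta_e-\varphi(e)\big)+\zeta_t\big(\theta_e+\varphi(e)\big).\tag{11}$$

Let $\psi=2\arcsin(\ell/2)$ be the apex angle of the triangle with sides $1,1,\ell$. All edges have length at least $1$, so the law of cosines gives $\gamma(e)\le\psi$. Consequently
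$$w(e)\le W(q(e))\qquad\text{if }q(e)\le\tfrac43.\tag{12}$$
In particular, edges of length $1$ have $w=0$. When $w(e)=0$, we have $Z_t(e)=(\omega^{-1}+\omega)\zeta_t(\theta_e)=\zeta_t(\theta_e)$. Thus (11) is a labelling.

In all three cases $w(e)\le\psi/\kappa-1$, so $\varphi(e)\ge(\pi-\psi)/2$. Each angle opposite $e$ has sine greater than $\ell/2$, since circumradii are less than $1$. It therefore exceeds $\psi/2$, and
$$\varphi(e)>\frac\pi2-\chi\qquad\text{for each angle $\chi$ opposite }e.\tag{13}$$

As a function of $\theta$, the rounding $\zeta_t$ has six equally spaced jumps per turn. The jumps $\omega^{j+1}-\omega^j=\omega^{j+2}$ run through the six units in cyclic order. Averaging the number of jumps between two directions gives
$$\big\langle\|\zeta_t(\theta)-\zeta_t(\theta')\|\big\rangle\le|\theta-\theta'|/\kappa.\tag{14}$$

**Proposition 6.** *For the labelling (11), every triangle satisfies $\langle\|b_t(T)\|\rangle\le3c(T)$. The inequality is strict if $\ell_2>1$.*

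*Proof.* Let $e_i$ be the side of length $\ell_i$, and write $w_i=w(e_i)$ and $\varphi_i=\varphi(e_i)$.

**Case I: $q_2>\frac43$.** By Lemma 5, it suffices to show that $\|b_t(T)\|\le1$ for all $t$.

Suppose the side $e'$ follows the side $e$ anticlockwise, and they meet at interior angle $\chi$. Then $\theta_{e'}=\theta_e+\pi-\chi$. Put
$$\mu_e=\theta_e-\varphi(e),\qquad \eta_e=\varphi(e)+\varphi(e')-\chi.$$
Since $\theta_{e'}+\varphi(e')=\mu_e+\eta_e+\pi$, we can regroup the six terms of the defect as
$$b_t(T)=\sum_{e\in\partial T}\big(\zeta_t(\mu_e)-\zeta_t(\mu_e+\eta_e)\big).$$

By (13), each $\eta_e$ is positive. Each is also at most $\pi/3$. Indeed, $\varphi_1,\varphi_2\le\pi/4$ and $\varphi_3\le\pi/3$. Moreover $\beta>\pi/6$, and $\gamma\ge\alpha>\pi/4$ because $\sin\alpha>\ell_2/2>1/\sqrt2$.

The three arcs $(\mu_e,\mu_e+\eta_e]$ occur in order around the circle. They are separated by gaps of length $\pi-2\varphi(e')\ge\pi/3$, and the arcs and gaps have total length $2\pi$. So each arc contains at most one jump of $\zeta_t$, and each gap contains at least one. Hence $-b_t(T)$ is a sum of distinct units, no two of which are cyclically consecutive. Such a sum is zero or a unit.

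**Case II: $q_2\le\frac43$.** Replace the labels of $e_2$ and $e_3$ by their rounded directions. Since $\zeta_t(\theta)=\zeta_t(\theta-\kappa)+\zeta_t(\theta+\kappa)$, inequality (14) shows that the change has mean norm at most $w_2+w_3$.

Let $\theta$ be the direction of $e_1$. After the replacement, and up to exchanging $\alpha$ and $\beta$, the defect is
$$\big(\zeta_t(\theta-\varphi_1)-\zeta_t(\theta-\alpha)\big)+\big(\zeta_t(\theta+\varphi_1)-\zeta_t(\theta+\beta)\big).$$
Put $u=\gamma/\kappa-1\ge0$, so that $\alpha+\beta-2\varphi_1=\kappa(w_1-u)$. By (14),
$$\langle\|b_t(T)\|\rangle\le\frac{|\alpha-\varphi_1|+|\beta-\varphi_1|}\kappa+w_2+w_3=\max\{\Delta,\ u-w_1,\ w_1-u\}+w_2+w_3.$$
By (12) and Lemma 4, $w_2+w_3\le0.34Q$. We treat the three terms of the maximum in turn. Each resulting bound is strict when $q_2>0$. Write $\sigma=\ell_2\ell_3$.

*(a) The term $\Delta$.* By Lemmas 4 and 5,
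$$\Delta+w_2+w_3\le\Delta+H(q_2)+\tfrac12q_3\le3c(T).$$

*(b) The term $u-w_1$.* Suppose first that $e_1$ is stressed. Then $T$ has a vertex in $B$, so $\ell_1=\ell_2=d$. In this case $u=\Delta/3$, and (a) applies.

Otherwise $w_1\ge f(\gamma)$, so $u-w_1\le\sqrt3\sin\gamma-\frac32$. We also have $\sigma-1\ge(\ell_2-1)+(\ell_3-1)\ge Q/3$. By (1),
$$3c(T)=\Big(\sqrt3\sin\gamma-\frac32\Big)+\sqrt3(\sigma-1)\sin\gamma\ge(u-w_1)+\frac Q2.$$
This suffices, since $w_2+w_3\le0.34Q$.

*(c) The term $w_1-u$.* Since $3c(T)\ge0.75Q$, it is enough to prove
$$w_1-u\le0.4Q.\tag{15}$$

If $\gamma\ge\pi/2$, the Delaunay angle condition gives $\gamma(e_1)=\gamma$. As $u\ge\frac12$ and $u\ge f(\gamma)$, we get $w_1\le u$.

Now let $\gamma<\pi/2$, and put $k=\cos\gamma\in(0,\frac12]$. Concavity of the cosine on $[\pi/3,\pi/2]$ and the law of cosines give
$$u\ge\tfrac12-k,\qquad Q=q_1-1+2\sigma k.$$
If $w_1\le0.4q_1$, then
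$$w_1-u\le0.4q_1-\tfrac12+k\le0.4(q_1-1+2k)\le0.4Q.$$

It remains to treat $w_1>0.4q_1$. Since $\frac12<0.4\cdot\frac43$, the definition of $w$ forces
$$w_1=f(\gamma(e_1))=W(p),\qquad\text{where}\quad p=1-2\cos\gamma(e_1)\le q_1.$$
Then $W(p)>0.4p$, so $p>\frac32$ by Lemma 4. Thus $\gamma(e_1)$ is obtuse and belongs to the neighbouring triangle. The Delaunay angle condition gives $k\ge(p-1)/2$, and therefore
$$\sigma^2\ge1+Q\ge p+\sigma(p-1).$$
This says $(\sigma-p)(\sigma+1)\ge0$, so $\sigma\ge p>\frac32$. Finally, $w_1\le p/2\le0.4p+0.1+0.2k$. Hence
$$w_1-u\le0.4(p-1)+1.2k\le0.4(q_1-1+2\sigma k)=0.4Q.$$
This proves (15) and the proposition. ∎

## 6. Proofs of the main results

**Proof of the Theorem.** Suppose a counterexample exists, and take $X$ as in Lemma 2.

If some triangle has $\ell_2>1$, then Proposition 6 and Lemma 1 give a labelling with
$$\langle N\rangle<3\sum_Tc(T)=3.$$
This contradicts Proposition 3.

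Otherwise every triangle has two sides of length $1$. Then $d=1$, and each longer edge is the diagonal of the unit rhombus formed by its two adjacent triangles. Label unit edges by $\zeta_t(\theta_e)$. Label each diagonal by the sum of the labels along two sides of its rhombus. The two choices of route give the same sum, because opposite sides are parallel. All defects now vanish, so $N\equiv0$. This again contradicts Proposition 3.

Thus there is no counterexample. A finite rearrangement of $\Lambda\setminus\{0\}$ has deficit $1$, so it equals $\Lambda\setminus\{v\}$ for some $v\in\Lambda$. It is therefore a translate of the original packing. ∎

**Proof of the Corollary.** Remove the overlapped lattice discs and insert the $n$ given discs. The resulting configuration is not contained in $\Lambda$, so its deficit is at least $2$. Hence at least $n+2$ discs were removed.

For sharpness, remove the three vertices of a lattice triangle and insert its centroid, which is then loose. Apply the loosening step of Lemma 2 another $n-1$ times. This produces a configuration with $n$ points outside $\Lambda$ and exactly $n+2$ lattice points missing. ∎
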